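\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\const}{const}
\newcommand{\re}{\mathop{\mathrm{Re}}}
\newcommand{\im}{\mathop{\mathrm{Im}}}

\begin{document}
\title[Products of real and quaternion random matrices]{Exact distributions of singular values for products of real and quaternion random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact distribution of every singular value of a product of independent real or quaternion Ginibre matrices, for any number of factors and any sizes. The generating function of the number of singular values above a given level is a Fredholm Pfaffian, whose entries are contour integrals of Gamma functions. The formula also covers inverse and truncated factors, and Brownian motion on $GL_n(\R)$ and $GL_n(\mathbb H)$. We use it to compute the limit laws of the $k$th smallest singular value for a fixed number of factors, and of the $k$th largest one when the number of factors is proportional to the size. The proofs use the Plancherel formula on the cone of positive matrices, and a separation of singular exponents which leads from the largest singular value to all the others.
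\end{abstract}
\maketitle

\section{Introduction}
The singular values of a product of independent complex Ginibre matrices can be described exactly. Akemann, Kieburg, and Wei \cite{AKW} and Akemann, Ipsen, and Kieburg \cite{AIK} showed that they form a determinantal point process. Kuijlaars and Zhang \cite{KZ} wrote its kernel as a double contour integral, and obtained the Meijer $G$-kernel at the hard edge. Strahov \cite{Strahov} treated the number of factors as a time, and computed the dynamical correlation functions. When the number of factors is proportional to the size, a further kernel appears at the soft edge. It was found by Akemann, Burda, and Kieburg \cite{ABK} and by Liu, Wang, and Wang \cite{LWW}, and it governs the crossover from the Tracy--Widom law to the Gaussian fluctuations of Lyapunov exponents. See Akemann and Ipsen \cite{AI} for a survey, and \cite{BS,CZ,WW} for later developments.

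These results depend on the Harish-Chandra--Itzykson--Zuber integral, which has no determinantal analogue for real symmetric or quaternion Hermitian matrices. Much less is known in these two classes, although real products are the ones that occur in dynamical systems and neural networks. The Lyapunov exponents were computed by Newman \cite{Newman} and Forrester \cite{Forrester}, and Hanin and Paouris \cite{HP} estimated the fluctuations around them. There are representations through Jack functions (Ahn and Strahov \cite{AS}) and through supermatrix integrals (Kieburg \cite{Kieburg}). Real products become determinantal if an antisymmetric matrix is inserted \cite{KFI}, but this changes the spectrum. Ahn \cite{Ahn1} proved tightness at the soft edge in the proportional regime. In \cite{Ahn2} he noted the absence of convergence results outside the complex case, and predicted that the limits agree with those of Brownian motion on $GL_n(\R)$ and $GL_n(\mathbb H)$. We know of no earlier explicit formula for the law of a singular value of a real or quaternion product with a general number of factors.

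The present paper gives such a formula for every singular value. We show that the number of singular values above a level has a Pfaffian generating function, with all ingredients explicit. In particular we obtain the laws of the norm and of the least singular value, and the mean density. The size and the number of factors enter through a single function of one variable, so that scaling limits follow by dominated convergence. This yields the orthogonal and symplectic counterparts of the hard edge laws of \cite{KZ} and of the soft edge laws of \cite{ABK,LWW}. It also confirms Ahn's prediction for the law of each of the largest singular values.

The method has two parts. First, we never use the joint density of the singular values. The Pfaffian structure lies in the dual variables of the spherical transform, where the Plancherel density is of the type to which de Bruijn's formulae apply. This gives the law of the largest singular value. The spherical transform was developed for complex products by Kieburg and K\"osters \cite{KK}. Related Pfaffians occur for hypergeometric functions of scalar matrix argument (Gupta and Richards \cite{GR}) and for discrete orthogonal and symplectic ensembles (Borodin and Strahov \cite{BoS}). Second, the identity for the largest singular value is linear in the law of the matrix. We test it on laws with an algebraic singularity of irrational order. It then splits into $n+1$ identities with different exponents, and these determine the laws of all singular values. This step is in the spirit of the use of Frobenius solutions for Selberg integrals by Forrester and Rains \cite{FR}.

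The results are stated in Section \ref{SMain}. Section \ref{STools} collects the classical facts that we need, Section \ref{SPf} constructs the Pfaffians, and Sections \ref{SProof} and \ref{SLimits} prove the exact formulae and the limit theorems.

\section{Main results}\label{SMain}
\subsection{Ensembles of product type}
We work over $\R$ ($\beta=1$) or over the quaternions $\mathbb H$ ($\beta=4$), and set
$$\theta=\beta/2,\qquad q=(-1)^\beta .$$
A Ginibre matrix has independent entries with density proportional to $e^{-|g|^2}$. Let $G_1,\ldots,G_m$ be independent Ginibre matrices, where $G_k$ has size $N_k\times N_{k-1}$. Put $n=N_0$, and assume that $\nu_k=N_k-n\geq0$. The squared singular values of the product are the eigenvalues $x_1\geq\ldots\geq x_n$ of
\begin{equation}\label{X}
X=(G_m\ldots G_1)^*(G_m\ldots G_1).
\end{equation}
A quaternion Hermitian $n\times n$ matrix has $n$ eigenvalues, and $\det$ denotes their product.

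Let $\Omega$ be the cone of positive definite $n\times n$ matrices, and let $K$ be the orthogonal or the compact symplectic group, acting by conjugation. Denote by $\Delta_i(X)$ the leading principal minors, with $\Delta_0=1$, and set
$$\eta_i=\Delta_i/\Delta_{i-1},\qquad \rho_i=-\theta(i-1),\qquad i=1,\ldots,n .$$

\begin{defn*}
A $K$-invariant random matrix $X\in\Omega$ is of \emph{product type with symbol $\varphi$} if
\begin{equation}\label{symbol}
\E\prod_{i=1}^n\eta_i(X)^{u_i-\rho_i}=\prod_{i=1}^n\frac{\varphi(u_i)}{\varphi(\rho_i)}
\end{equation}
for all $u_1,\ldots,u_n$ in a strip $\rho_n-\delta<\re u<\delta$, with absolute convergence. We require $\varphi$ to be holomorphic in the strip, positive on its real points, and to decay faster than any power of $|u|$ in closed substrips.
\end{defn*}

The matrix (\ref{X}) is of product type, with $\delta=\theta$ and
$$\varphi(u)=\prod_{k=1}^m\Gamma(u+\theta N_k).$$
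Indeed, successive QR decompositions give $X=T^*T$ with $T=T_m\ldots T_1$. Here the $T_k$ are independent upper triangular matrices, and the variables $(T_k)_{ii}^2$ are independent and Gamma distributed with parameters $\theta(N_k-i+1)$.

Further examples follow from Proposition \ref{PSph}(a) below. The inverse $X^{-1}$ has symbol $\varphi(\rho_n-u)$, and symbols multiply when an independent invariant factor is added. A factor which is an $N\times n$ block of a Haar matrix of size $N'$, where $N\geq n$, contributes $\Gamma(u+\theta N)/\Gamma(u+\theta N')$. If $g$ is Brownian motion on $GL_n(\R)$ or $GL_n(\mathbb H)$ at a fixed time, then a constant multiple of $g^*g$ has symbol $e^{\gamma u^2/\beta}$, with $\gamma$ proportional to the time.

For $s>0$ let $\cN(s)$ be the number of eigenvalues of $X$ greater than $s$, so that $\Prob(x_k\leq s)=\Prob(\cN(s)<k)$. Our formulae are written in terms of
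\begin{equation}\label{Lambda}
\Lambda(u)=s^{-u}\varphi(u)\Gamma(u+\theta n),\qquad \Psi(u)=\frac{\Lambda(u)}{\Gamma(u+1-\theta)} .
\end{equation}
For the Ginibre product, $\Lambda(u)=s^{-u}\prod_{k=0}^m\Gamma(u+\theta N_k)$. Fix $0<c<\min(\delta,\frac12)$, and let $R$ be the line $\re u=c$. \emph{All vertical lines are oriented upwards, and every contour integral includes the factor $\frac1{2\pi i}$.}

For skew-symmetric matrices $C$ and $B$ indexed by a set $J$ of integers, define the Fredholm Pfaffian
\begin{equation}\label{FP}
\Pf(C,B)=\sum_{S\subset J,\ |S|\ \mathrm{even}}\Pf(C_S)\Pf(B_S).
\end{equation}
Here $C_S$ and $B_S$ are finite principal submatrices, and the empty set contributes $1$. The square of $\Pf(C,B)$ is $\det(I-CB)$. We specify skew-symmetric matrices by their entries above the diagonal, and entries that are not listed vanish.

\subsection{The factors are real matrices}
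Let $\beta=1$. Set $\kappa_{-1}=1$, and for $j,l\geq0$ set
$$\kappa_j=\frac{(-1)^{\lfloor (j-1)/2\rfloor}}{\pi}\,\Gamma\Big(\frac{j+1}2\Big)\Lambda\Big(-\frac j2\Big),\qquad f_j(u)=\frac{\Psi(u)}{u+j/2},$$
\begin{equation}\label{abw}
\begin{gathered}
a_j=\int_Rf_j(u)\,du,\qquad b_j=\int_Rf_j(u)\tan(\pi u)\,du,\\
\omega_{jl}=\int_R\int_Rf_j(u)f_l(v)\tan\pi(u-v)\,du\,dv .
\end{gathered}
\end{equation}

\begin{thm}\label{TReal}
Let $X$ be a real matrix of product type, for example the matrix (\ref{X}). For all $n\geq1$, $s>0$, and $\zeta\in\C$,
$$\E\Big[(1-\zeta)^{\lceil\cN(s)/2\rceil}(1+\zeta)^{\lfloor\cN(s)/2\rfloor}\Big]=\Pf(C,B),$$
where $J=\{-1,0,\ldots,n-1\}$, and
$$C_{j,j+1}=\frac1{\kappa_j\kappa_{j+1}},\qquad B_{-1,l}=\zeta a_l,$$
$$B_{jl}=\zeta(a_jb_l-a_lb_j)+\zeta^2\omega_{jl}\qquad(0\leq j<l).$$
\end{thm}

At $\zeta=1$ this is $\Prob(x_1\leq s)$. The formula determines the whole law of $\cN=\cN(s)$, because its left-hand side equals
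\begin{equation}\label{UV}
U(1-\zeta^2)+(1-\zeta)V(1-\zeta^2),
\end{equation}
where $U(\tau)=\sum_k\Prob(\cN=2k)\tau^k$ and $V(\tau)=\sum_k\Prob(\cN=2k+1)\tau^k$. The part of (\ref{UV}) that is odd in $\zeta$ gives $V$, and the rest gives $U$.

As an illustration take $m=1$, $n=2$, $N_1=3$. Then $\kappa_0=-\frac12$, $\kappa_1=\sqrt{s/\pi}$, $a_0=(s+\frac12)e^{-s}$, and $a_0b_1-a_1b_0=-\frac12\sqrt{s/\pi}\,e^{-s}$. The coefficient of $\zeta$ gives $\Prob(\cN=1)=2se^{-s}$, in agreement with the Wishart density $|x_1-x_2|e^{-x_1-x_2}$.

\subsection{The factors are quaternion matrices}
Let $\beta=4$, and set $\kappa_j=(-1)^{j+1}(j+1)!\,\Lambda(-j)$ for $j\geq0$.

\begin{thm}\label{TQuat}
Let $X$ be a quaternion matrix of product type, for example the matrix (\ref{X}). For all $n\geq1$, $s>0$, and $\zeta\in\C$,
$$\E(1-\zeta)^{\cN(s)}=\Pf(C,B),$$
where $J=\{0,\ldots,2n-1\}$, and
$$C_{jl}=\frac{\kappa_{j+1}\kappa_{j+3}\ldots\kappa_{l-2}}{\kappa_j\kappa_{j+2}\ldots\kappa_{l-1}}\qquad(j<l,\ j\text{ even},\ l\text{ odd}),$$
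\begin{equation}\label{B4}
B_{jl}=\zeta\int_R\frac{(l-j)\Psi(u)\,du}{(u+j-1)(u+j)(u+l-1)(u+l)} .
\end{equation}
\end{thm}

In both theorems the left-hand side is $\E(\zeta;q)_{\cN(s)}$, where $(\zeta;q)_N=\prod_{i=0}^{N-1}(1-\zeta q^i)$. Neither formula changes when $\Lambda$ is multiplied by a constant.

\begin{cor}
The one-point density of the eigenvalues is $-\frac{d}{ds}\E\cN(s)$, where
$$\E\cN(s)=-\frac{a_0}{\kappa_0}-\sum_{j=0}^{n-2}\frac{a_jb_{j+1}-a_{j+1}b_j+2\omega_{j,j+1}}{\kappa_j\kappa_{j+1}}\qquad(\beta=1),$$
and $\E\cN(s)=-\sum_{j<l}C_{jl}B_{jl}\big|_{\zeta=1}$ for $\beta=4$.
\end{cor}
\begin{proof}
For $\beta=4$ take the coefficient of $\zeta$. For $\beta=1$ the coefficients of $\zeta$ and $\zeta^2$ are $-\Prob(\cN\text{ odd})$ and $-\E\lfloor\cN/2\rfloor$. The part of $B$ linear in $\zeta$ has rank at most two, so only sets with $|S|=2$ contribute to them.
\end{proof}

\subsection{The hard edge scaling limit}
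Given a function $\Lambda$, denote by $\mathcal G_\beta(\zeta;\Lambda)$ the series (\ref{FP}) built from it as above, with $J=\{-1,0,1,\ldots\}$ for $\beta=1$ and $J=\{0,1,\ldots\}$ for $\beta=4$. For the two functions $\Lambda$ below the series converges to an entire function of $\zeta$.

\begin{thm}\label{THard}
Let $X$ be given by (\ref{X}), with $m\geq2$ and $\nu_1,\ldots,\nu_m$ fixed, and let $n\to\infty$. For every $y>0$ the number of eigenvalues smaller than $y/(\theta n)$ converges in distribution to a random variable $\cN$ with
$$\E(\zeta;q)_{\cN}=\mathcal G_\beta(\zeta;\Lambda),\qquad\Lambda(u)=y^u\prod_{k=1}^m\Gamma\big(\theta(\nu_k+1)-u\big).$$
For each fixed $k$, the variable $\theta n\,x_{n+1-k}$ converges in distribution to a law on $(0,\infty)$.
\end{thm}

\subsection{The number of factors is proportional to the size}
Denote by $\psi$ the digamma function.

\begin{thm}\label{TSoft}
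Let $X$ be given by (\ref{X}). Assume that $n\to\infty$ and $\sum_{k=0}^m1/N_k\to\gamma\in(0,\infty)$, and set $\ell_n=\sum_{k=0}^m\psi(\theta N_k)$. For every $y\in\R$, the variable $\cN(e^{\ell_n+y})$ converges in distribution to a random variable $\cN$ with
$$\E(\zeta;q)_{\cN}=\mathcal G_\beta(\zeta;\Lambda),\qquad\Lambda(u)=\exp\Big(\frac{\gamma u^2}{\beta}-yu\Big).$$
For each fixed $k$, the variable $\log x_k-\ell_n$ converges in distribution to a law on $\R$. The same limits hold for the Brownian ensemble with symbol $e^{\gamma u^2/\beta}$, with $\ell_n=\log(\theta n)$.
\end{thm}

For square factors the assumption reads $m/n\to\gamma$. At $\beta=2$ the functions $\Psi$ in Theorems \ref{THard} and \ref{TSoft} are, up to a change of variable, those in the double contour integrals of \cite{KZ} and \cite{LWW}.

We end this section with some questions which are not settled here. The formulae concern one level $s$ and one time $m$. They do not give joint laws at several levels or times, and we do not claim that the eigenvalues form a Pfaffian point process. We also do not carry out the asymptotic analysis in the bulk, or the limit $\gamma\to0$, where the Tracy--Widom laws with $\beta=1,4$ should be recovered.

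\section{Spherical functions and Pfaffian identities}\label{STools}
Set $d=\theta(n-1)+1$, and let $d^*X=(\det X)^{-d}dX$ be the invariant measure on $\Omega$. For $u\in\C^n$ and a $K$-invariant function $p$ define
$$F_u(X)=\int_K\prod_{i=1}^n\eta_i(kXk^*)^{u_i-\rho_i}\,dk,\qquad\widehat p(u)=\int_\Omega p(X)F_u(X)\,d^*X .$$
The left-hand side of (\ref{symbol}) is $\E F_u(X)$. Write $u^*=(\rho_n-u_1,\ldots,\rho_n-u_n)$.

\begin{prop}\label{PSph}
(a) The function $F_u$ is entire and symmetric in $u$. We have $F_\rho=1$, $|F_u|\leq F_{\re u}$, $F_u(X^{-1})=F_{u^*}(X)$, and
$$\int_KF_u(X^{1/2}kYk^*X^{1/2})\,dk=F_u(X)F_u(Y).$$
The Laplace--Beltrami operator $\mathcal D$ of $\Omega$ has polynomial coefficients and is symmetric with respect to $d^*X$. In a suitable normalization, $\mathcal DF_u=\big(\sum_i(u_i-\rho_n/2)^2+\const\big)F_u$.

(b) For $\re u_i>0$ and $\sigma>-1$,
$$\int_{X<1}F_u(X)\det(1-X)^\sigma d^*X=\const\prod_{i=1}^n\frac{\Gamma(u_i)}{\Gamma(u_i+\sigma+d)} .$$

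(c) Let $e\in\R$, and let $p,p'$ be $K$-invariant, with $(\det X)^{e}p$ and $(\det X)^{-e}p'$ in $L^2(d^*X)$. Then
$$\int_\Omega pp'\,d^*X=\const\int_{\re u_i=e+\rho_n/2}\widehat p(u)\,\widehat{p'}(u^*)\mu(u)\,du,$$
where $\mu(u)=\prod_{i\neq j}\Gamma(u_i-u_j+\theta)/\Gamma(u_i-u_j)$.

(d) Let $\mathsf e_r(X)$ be the $r$th elementary symmetric function of the eigenvalues, and $1_I$ the indicator vector of $I\subset\{1,\ldots,n\}$. Then
$$\mathsf e_r(X)F_u(X)=\sum_{|I|=r}\ \prod_{i\in I,\,j\notin I}\frac{u_i-u_j+\theta}{u_i-u_j}\,F_{u+1_I}(X).$$
\end{prop}
\begin{proof}
For (a)--(c) see Faraut and Kor\'anyi \cite{FK}, Theorem VII.1.7 and Chapter XIV. If $\lambda=u-\rho$ is a partition, then $F_u$ is a normalized Jack polynomial and (d) is the Pieri rule, see Macdonald \cite[Ch.~VI]{Mac}. After the denominators are cleared, both sides of (d) are entire, and are bounded by a polynomial times $e^{\const|\re u|}$. Carlson's theorem in the variables $\lambda_i-\lambda_{i+1}$ and $\lambda_n$ extends (d) to all $u$.
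\end{proof}

Let $L$ be the line $\re u=\rho_n-c$. Apply (b) and (c) to the indicator $p'$ of the set $\{X<1\}$, with $e=\rho_n/2-c$. This gives
\begin{equation}\label{Planch}
\int_{X<1}p\,d^*X=\const\int_{L^n}\widehat p(u)\mu(u)\prod_{i=1}^nh(u_i)\,du,\qquad h(u)=\frac{\Gamma(\rho_n-u)}{\Gamma(1-u)},
\end{equation}
whenever $(\det X)^ep\in L^2(d^*X)$. Up to a sign, $\mu(u)$ equals
\begin{equation}\label{mu}
\begin{cases}\prod_{i<j}(u_i-u_j)\tan\pi(u_i-u_j),&\beta=1,\\[2pt]
\prod_{i<j}(u_i-u_j)^2\big((u_i-u_j)^2-1\big),&\beta=4.\end{cases}
\end{equation}

We use four standard identities, see de Bruijn \cite{dB} and Stembridge \cite{Stem}.

(P1) Schur's identity: $\prod_{i<j}\tan\pi(u_i-u_j)$ is a nonzero constant times $\Pf[\tan\pi(u_i-u_j)]$. For odd $n$ the matrix is bordered by ones.

(P2) De Bruijn's formulae: for a skew-symmetric kernel $k$ and even $n$,
$$\int\det[f_j(u_i)]\Pf[k(u_i,u_l)]\,du=n!\Pf\Big[\iint f_j(u)f_l(v)k(u,v)\,du\,dv\Big].$$
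For odd $n$ the two Pfaffians are bordered by $k_0(u_i)$ and by $\int f_jk_0$, where $k_0$ is any function. For a determinant of order $2n$,
$$\int\det[f_j(u_i),\,g_j(u_i)]\,du=n!\Pf\Big[\int(f_jg_l-f_lg_j)\,du\Big].$$

(P3) If $A$ is skew-symmetric and invertible, and $A^{-T}$ is its inverse transpose, then $\Pf(A+B)=\Pf(A)\Pf(A^{-T},B)$.

(P4) Consider two skew-symmetric matrices of the same even order. The first has ones just above the diagonal. The second has the entry $1$ at $(i,j)$, $i<j$, when $i$ is in an odd position and $j$ is in an even position. Both have Pfaffian $1$, and each is the inverse transpose of the other.

\section{Pfaffians defined by contour integrals}\label{SPf}
In this section $s=1$. The function $\varphi$ is any function that is holomorphic near the closed strip between $L$ and $R$, and decays there like a sufficiently high power of $|u|$, depending only on $n$. We write $\varphi^{\otimes n}(u)=\prod_i\varphi(u_i)$.

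\begin{prop}\label{PPf}
There is a symmetric function $w_\zeta$ on $(L\cup R)^n$, polynomial in $\zeta$ and of polynomial growth in $u$, such that $\cL_\zeta(\Phi)=\int\Phi w_\zeta\,du$ has the following properties.

(a) $\cL_1(\Phi)$ is a nonzero constant times $\int_{L^n}\Phi\,\mu\prod_ih(u_i)\,du$.

(b) $\cL_\zeta(\varphi^{\otimes n})=\const\cdot\Pf(A+B)$ for every $\varphi$. Here $B$ is the matrix of Theorem \ref{TReal} or \ref{TQuat}, extended by a zero row and column if $\beta=1$ and $n$ is even. The entries of $A$ are monomials in the $\kappa_j$, and $\const\cdot\Pf(A)=\varphi^{\otimes n}(\rho)$.

(c) If no $\kappa_j$ vanishes, then $\cL_\zeta(\varphi^{\otimes n})=\varphi^{\otimes n}(\rho)\Pf(C,B)$.
\end{prop}

\begin{proof}[Proof for $\beta=4$]
Here $h(u)=-1/\prod_{k=0}^{2n-2}(u+k)$. By (\ref{mu}), $\mu$ is up to a sign the Vandermonde determinant of the $2n$ points $u_i\pm\frac12$. We write it in the basis
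$$p_j(y)=\prod_{0\leq k<2n,\ k\neq j}\big(y+k-\tfrac12\big),\qquad 0\leq j<2n .$$
Since $\Psi(u)=\varphi(u)\prod_{k=-1}^{2n-1}(u+k)$, the integrand $W_{jl}(u)$ of (\ref{B4}) satisfies
$$W_{jl}(u)=-\varphi(u)h(u)\Big[p_j(u-\tfrac12)p_l(u+\tfrac12)-p_j(u+\tfrac12)p_l(u-\tfrac12)\Big].$$
Let $w_\zeta$ be a constant times $\mu\prod_ih(u_i)$, with an extra factor $\zeta-1$ for each variable on $R$. Then (a) holds, and (P2) gives
$$\cL_\zeta(\varphi^{\otimes n})=\const\cdot\Pf\Big[\int_LW_{jl}\,du-(1-\zeta)\int_RW_{jl}\,du\Big].$$
Move $L$ to $R$. For $j<l$ the function $W_{jl}$ has a pole only if $l=j+1$. This pole is at $u=-j$, with residue $-\Psi'(-j)=-\kappa_j$. The matrix therefore equals $A+B$, where $A_{j,j+1}=\kappa_j$.

The Pfaffian $\Pf(A)=\kappa_0\kappa_2\ldots\kappa_{2n-2}$ is a nonzero constant times $\varphi^{\otimes n}(\rho)$, which fixes the normalization of $w_\zeta$. A diagonal rescaling of (P4) shows that $A^{-T}=C$. Now (c) follows from (P3).
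\end{proof}

\begin{proof}[Proof for $\beta=1$]
Set $h_+(u)=\Gamma(u)/\Gamma(u+\frac{n+1}2)$. By the reflection formula, $h=\pm h_+$ for odd $n$, and $h=\pm h_+\tan\pi u$ for even $n$. The polynomials $p_j(u)=\prod_{0\leq k<n,\,k\neq j}(u+k/2)$ form a basis of the polynomials of degree less than $n$. The duplication formula gives $p_jh_+\varphi=f_j$.

We identify a vector $(a_j)$ with the 1-form $a=\sum_ja_je_j$, and a skew-symmetric matrix $(\omega_{jl})$ with the 2-form $\omega=\sum_{j<l}\omega_{jl}e_j\wedge e_l$, where $0\leq j,l<n$. Let $a^L,b^L,\omega^L$ be given by (\ref{abw}) with $L$ in place of $R$, and put
$$a^\zeta=a^L-(1-\zeta)a,\qquad\omega^\zeta=\omega^L-(1-\zeta^2)\omega .$$
With an additional coordinate $e$, define
$$\Pi_\zeta=\begin{cases}\Pf(e\wedge a^\zeta+\omega^\zeta),&n\text{ odd},\\ \Pf(\omega^\zeta+a^\zeta\wedge b^L),&n\text{ even}.\end{cases}$$
Apply (P2) on the contour $L\cup R$. It shows that $\Pi_\zeta=\int\varphi^{\otimes n}w_\zeta\,du$, where $w_\zeta$ is the product of $\det[p_j(u_i)h_+(u_i)]$ and a Pfaffian of bounded trigonometric functions. For $\zeta=1$ only $L$ occurs. The kernel is then $\tan\pi(u-v)$ for odd $n$, and for even $n$ it is
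$$\tan\pi(u-v)+\tan\pi v-\tan\pi u=-\tan\pi u\,\tan\pi v\,\tan\pi(u-v).$$
In both cases (a) follows from (P1) and (\ref{mu}).

Next we move $L$ to $R$. Note that $\kappa_j=-\Psi(-j/2)$ for even $j\geq0$. For odd $j$ we have $\Psi(-j/2)=0$ and $\kappa_j=\Psi'(-j/2)/\pi$. Hence $f_j$ has a pole in the strip only for even $j$, and $f_j\tan\pi u$ has one only for odd $j$. In each case the pole is at $-j/2$, with residue $-\kappa_j$. Thus
$$a^L=a+\mathsf r,\quad b^L=b+\mathsf t,\qquad\mathsf r=\sum_{j\ \mathrm{even}}\kappa_je_j,\quad\mathsf t=\sum_{i\ \mathrm{odd}}\kappa_ie_i .$$
In $\omega^L$ we move the two contours together, so that no pole of $\tan\pi(u-v)$ is met. At an integer point $-j/2$ we let them cross one after the other. The two residues contribute $b^{(j)}\wedge\kappa_je_j$, where $b^{(j)}$ is the form $b$ computed on the line $\re u=-j/2$. Since $b^{(j)}=b+\sum_{i\ \mathrm{odd},\,0<i<j}\kappa_ie_i$, we obtain
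\begin{equation}\label{res}
a^\zeta=\mathsf r+\zeta a,\qquad\omega^\zeta=\sum_{\substack{0<i<j<n\\ i\ \mathrm{odd},\ j\ \mathrm{even}}}\kappa_i\kappa_j\,e_i\wedge e_j+b\wedge\mathsf r+\zeta^2\omega .
\end{equation}

For even $n$ we introduce both $e$ and one more coordinate $e_n$, with the convention $\kappa_n=1$ in this proof. Then
$$\Pi_\zeta=\pm\Pf\big(e\wedge a^\zeta+\omega^\zeta+(e+b^L)\wedge e_n\big).$$
Indeed, the last term must occur in the Pfaffian, and it allows us to replace $e$ by $-b^L$ in the first term.

For either parity make the unipotent change of coordinates $e_{-1}=e+b$. By (\ref{res}), $\pm\Pi_\zeta$ is the Pfaffian of
$$\sum_{\substack{-1\leq i<j\leq2\lfloor n/2\rfloor\\ i\ \mathrm{odd},\ j\ \mathrm{even}}}\kappa_i\kappa_j\,e_i\wedge e_j\ +\ \Big[\zeta(e_{-1}-b)\wedge a+\zeta^2\omega\Big].$$
The bracket is $B$, and we denote the sum by $A$. By (P4), $\Pf(A)=\prod_{j=0}^{n-1}\kappa_j$, which is a nonzero constant times $\varphi^{\otimes n}(\rho)$. We normalize $w_\zeta$ accordingly. Also by (P4), $A^{-T}$ is tridiagonal with entries $1/(\kappa_j\kappa_{j+1})$. For even $n$ the row $n$ of $B$ vanishes, so that only sets $S\subset J$ contribute in (P3). This proves (b) and (c).
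\end{proof}

\section{Proof of Theorem \ref{TReal} and Theorem \ref{TQuat}}\label{SProof}
Let $\cN(X)$ be the number of eigenvalues of $X$ greater than $1$. The main step is the following inversion formula, in which no product structure is assumed.

\begin{prop}\label{PInv}
For every $K$-invariant $p\in C_c^\infty(\Omega)$ and every $\zeta\in\C$,
\begin{equation}\label{inv}
\int_\Omega p(X)\,(\zeta;q)_{\cN(X)}\,d^*X=\cL_\zeta(\widehat p).
\end{equation}
\end{prop}

For $\zeta=1$ this is (\ref{Planch}), up to a constant. We deduce the general case by testing both sides on a special family.

Fix an integer $M$ such that $(1+|u|)^{-2M}w_\zeta$ is integrable. Fix numbers $\alpha$ and $\sigma$ that are large compared with $M$ and $n$, with \emph{$\sigma$ irrational}. For a symmetric polynomial $Q$ of the eigenvalues, and $t>0$, set
\begin{equation}\label{family}
p(X)=Q(X)(\det X)^\alpha\det(1-X)^\sigma\mathbf 1_{X<1},\qquad p_t(X)=p(e^{-t}X).
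\end{equation}
Then $\widehat p_t(u)=e^{t\sum_i(u_i-\rho_i)}\widehat p(u)$.

Let $\cE_j$ be the space of real-analytic functions of $t\in(0,\infty)$ which, for small $t$, equal $t^{j\sigma}$ times a function meromorphic at $0$. We allow complex values. Clearly $\cE_j\cE_l\subset\cE_{j+l}$. Since $\sigma$ is irrational, nonzero elements of different $\cE_j$ have different leading exponents at $0$. Hence \emph{the sum of the spaces $\cE_j$ is direct}.

\begin{prop}\label{PLeft}
The coefficient of $\zeta^j$ in $\int p_t\,(\zeta;q)_{\cN}\,d^*X$ belongs to $\cE_j$.
\end{prop}
\begin{proof}
Rescale, so that $p_t$ becomes $p$ and the level becomes $s=e^{-t}$. In the ordered eigenvalues, $d^*X$ is proportional to $\triangle(x)^\beta\prod_ix_i^{-d}dx_i$, where $\triangle(x)=\prod_{i<l}(x_i-x_l)$. We have
$$(\zeta;q)_{\cN}=\sum_{I\subset\{1,\ldots,\cN\}}(-\zeta)^{|I|}q^{|I|(|I|-1)/2}q^{\iota(I)},$$
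where $\iota(I)$ is the number of pairs $l<i$ with $i\in I$ and $l\notin I$. Write $y=(x_i)_{i\in I}$ and $z=(x_l)_{l\notin I}$. Then
$$q^{\iota(I)}\triangle(x)^\beta=\triangle(y)^\beta\triangle(z)^\beta\prod_{i,l}(y_i-z_l)^\beta,$$
and the right-hand side is a polynomial which depends on $I$ only through $j=|I|$. Summing over $I$ removes the ordering between $y$ and $z$. So the coefficient of $\zeta^j$ is the integral of a polynomial against the weights $x^{\alpha-d}(1-x)^\sigma$, over the region
$$1>y_1>\ldots>y_j>s,\qquad1>z_1>\ldots>z_{n-j}>0 .$$
The substitution $y_i=1-(1-s)v_i$ shows that it equals $(1-s)^{j\sigma}$ times a function analytic near $(0,1]$.
\end{proof}

\begin{prop}\label{PTransform}
For some $D$, the function $\widehat p$ is a finite linear combination of functions $\varphi^{\otimes n}$ with
$$\varphi(u)=P(u)g_D(u),\qquad g_D(u)=\frac{\Gamma(u+\alpha)}{\Gamma(u+\alpha+\sigma+d+D)},$$
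where $P$ is a polynomial of degree at most $D$.
\end{prop}
\begin{proof}
We claim that $\widehat p=H\,g_D^{\otimes n}$, where $H$ is a symmetric polynomial of degree at most $D$ in each variable. This suffices, since such polynomials are spanned by the $P^{\otimes n}$.

For $Q=1$ the claim is Proposition \ref{PSph}(b). Suppose that it holds for $Q$. Both $g_D(u)$ and $g_D(u+1)$ are linear functions times $g_{D+1}(u)$. By Proposition \ref{PSph}(d), the transform of $\mathsf e_rp$ is therefore $H'g_{D+1}^{\otimes n}$, where $H'$ is a symmetric rational function. It has at most simple poles on the hyperplanes $u_i=u_j$, and it is $O(|u_i|^{D+1})$ in each variable. By symmetry the poles cancel, so the claim holds for $\mathsf e_rQ$. The $\mathsf e_r$ generate all symmetric polynomials.
\end{proof}

\begin{prop}\label{PRight}
The coefficient of $\zeta^j$ in $\cL_\zeta(\widehat p_t)$ belongs to $\cE_j$.
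\end{prop}
\begin{proof}
By Proposition \ref{PTransform} and Proposition \ref{PPf}(b), it is enough to study $\Pf(A+B)$ for the function $e^{tu}P(u)g_D(u)$. The entries of $A$ are in $\cE_0$. We show that the coefficient of $\zeta^k$ in each entry of $B$ is in $\cE_k$.

Each of the integrals $a_j$ (for $\beta=1$) and $B_{jl}/\zeta$ (for $\beta=4$) has the form $\int_Re^{tu}g(u)\,du$. Here $g$ decays like a high power of $|u|$, and is a polynomial times a product of ratios
$$\frac{\Gamma(u+\alpha')}{\Gamma(u+\alpha'+\sigma')},\qquad\alpha'\geq0,\quad\sigma'>0 .$$
These ratios are $g_D(u)$, possibly one factor $1/(u+\alpha')$, and, when $\beta=1$ and $n$ is even, the factor $\Gamma(u+1)/\Gamma(u+\frac32)$. The last case is exactly the one in which $d$ is a half-integer. So the sum of the $\sigma'$ is always congruent to $\sigma$ modulo $1$.

Each ratio is the Laplace transform of $e^{-\alpha't}(1-e^{-t})^{\sigma'-1}/\Gamma(\sigma')$. Convolution adds the exponents $\sigma'$, and the polynomial acts by differentiation. Consequently the integral vanishes for $t\leq0$, and for $t>0$ it equals $t^{\sigma_0}Z(t)$. Here $\sigma_0>1$ can be taken the same for all entries, $\sigma_0-\sigma$ is an integer, and $Z$ is analytic near $[0,\infty)$. The integral is thus in $\cE_1$, which finishes the case $\beta=4$.

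Let $\beta=1$, and write $a_j(t)=t^{\sigma_0}Z_j(t)$ for $t>0$. The contour integral shows that $a_j(t)=O(e^{ct})$. We use the formula
$$\tan\pi u=\frac1{2\pi}\int_0^\infty\frac{e^{ur}-e^{-ur}}{\sinh(r/2)}\,dr,\qquad|\re u|<\tfrac12 .$$
It gives
$$\omega_{jl}(t)=\frac1{2\pi}\int_0^t\frac{a_j(t+r)a_l(t-r)-a_j(t-r)a_l(t+r)}{\sinh(r/2)}\,dr,$$
and the substitution $r=tv$ shows that $\omega_{jl}\in\cE_2$.

The same formula shows that $b_j(t)$ is the mean of the two boundary values, on the positive axis, of
$$Y_j(t)=\frac1{2\pi}\int_0^\infty\frac{a_j(r)\,dr}{\sinh((r-t)/2)} .$$
These boundary values are real-analytic, because $a_j$ is. The jump of $Y_j$ across the positive axis is $2ia_j(t)$. Therefore $Y_j(t)+(-t)^{\sigma_0}Z_j(t)/\sin\pi\sigma_0$ has no jump near $0$. It is bounded there, and hence analytic. Taking the mean of the boundary values, we find
$$b_j+\cot(\pi\sigma)\,a_j\in\cE_0 .$$
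The terms with the cotangent cancel in $a_jb_l-a_lb_j$, so this expression belongs to $\cE_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PInv}]
By (\ref{Planch}) and Proposition \ref{PPf}(a), there is a constant $c_0$ such that
$$\int p_t\,(1;q)_{\cN}\,d^*X=c_0\,\cL_1(\widehat p_t)\qquad\text{for all }Q\text{ and all }t>0 .$$
Each side is the sum over $j$ of the coefficients considered in Propositions \ref{PLeft} and \ref{PRight}. The sum of the $\cE_j$ is direct, so the equality holds for each $j$ separately. For $j=0$ both coefficients equal $\widehat p_t(\rho)$, whence $c_0=1$. This proves (\ref{inv}) for the family (\ref{family}) and all $\zeta$.

Now let $p\in C_c^\infty(\Omega)$ be $K$-invariant, and choose $t>0$ so that its support lies in $\{X<e^t\}$. Then
$$p(e^tX)=Q_0(X)(\det X)^\alpha\det(1-X)^\sigma\mathbf 1_{X<1}$$
with $Q_0$ smooth. Approximate $Q_0$ by polynomials in the $C^{2M}$ norm on $\{0\leq X\leq1\}$, and average them over $K$. This produces functions $p^{(k)}$ of the family (\ref{family}), with
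$$\big|\mathcal D^i(p^{(k)}_t-p)(e^tX)\big|\leq o(1)\,(\det X)^{\alpha-2M}\mathbf 1_{X<1},\qquad i\leq M .$$
On $\{X<1\}$ each $\eta_i$ lies between $\det X$ and $1$. So for $u\in(L\cup R)^n$ the function $|F_u|$ is bounded there by a fixed negative power of $\det X$. As $\alpha$ and $\sigma$ are large, we may integrate by parts, and Proposition \ref{PSph}(a) gives
$$\sup_{u\in(L\cup R)^n}(1+|u|)^{2M}\big|\widehat p^{\,(k)}_t(u)-\widehat p(u)\big|\to0 .$$
Both sides of (\ref{inv}) therefore pass to the limit.
\end{proof}

We can now prove the two theorems. The matrix $X/s$ has symbol $s^{-u}\varphi(u)$, so we write the argument for $s=1$. Let $Y$ be independent of $X$, with a $K$-invariant density $\chi\in C_c^\infty(\Omega)$ relative to $d^*X$. Given $X$, the $K$-average of the law of $X^{1/2}YX^{1/2}$ has a smooth compactly supported density. By Proposition \ref{PSph}(a) its transform is $F_u(X)\widehat\chi(u)$.

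Apply Proposition \ref{PInv} and take the expectation over $X$. Fubini's theorem applies, because $\widehat\chi$ decays rapidly and $\E F_{\re u}(X)<\infty$ on $(L\cup R)^n$. We get
$$\E(\zeta;q)_{\cN(X^{1/2}YX^{1/2})}=\frac{\cL_\zeta(\varphi^{\otimes n}\widehat\chi)}{\varphi^{\otimes n}(\rho)} .$$
Let the support of $\chi$ shrink to the identity. Then $\widehat\chi\to1$ boundedly on the contours, and by Proposition \ref{PPf}(c) the right-hand side tends to $\Pf(C,B)$. The left-hand side tends to $\E(\zeta;q)_{\cN(s)}$ for each level $s$ which is almost surely not an eigenvalue, hence for all but countably many $s$. Finally, $\Pf(C,B)$ is continuous in $s$ and $\E(\zeta;q)_{\cN(s)}$ is right-continuous, so they agree for all $s$. Theorems \ref{TReal} and \ref{TQuat} are proved.\qed

\section{Proof of Theorem \ref{THard} and Theorem \ref{TSoft}}\label{SLimits}
For Theorem \ref{THard} we apply the exact formulae to $X^{-1}$ at the level $s=\theta n/y$. For Theorem \ref{TSoft} we apply them to $X$ at the level $s=e^{\ell_n+y}$. Let $\Lambda_n$ be the function (\ref{Lambda}), normalized by $\Lambda_n(0)=1$, and normalize the limiting $\Lambda$ in the same way. Below, $C_0$ denotes constants independent of $n$.

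\begin{prop}\label{PBounds}
In each case the following holds for large $n$.

(a) $\Lambda_n\to\Lambda$ pointwise on $\{\re u\leq c\}$.

(b) $|\Lambda_n(u)|\leq C_0e^{-2|\im u|}$ on $R$.

(c) $\Lambda_n$ is log-convex on $(-\theta n,c]$, and $\Lambda_n(-r)\geq C_0^{-1-r}\,\Gamma(1+r)^2$ for $0\leq r<\theta n$.
\end{prop}
\begin{proof}
Log-convexity is inherited from the Gamma function. Set
$$E_n(u)=\frac{\Gamma(u+\theta n)}{(\theta n)^u\,\Gamma(\theta n)} .$$
Then $E_n\to1$ pointwise, and $|E_n|\leq E_n(c)\leq1$ on $R$. Moreover $E_n(-r)\geq1$, since $\log\Gamma$ is convex and $\psi(x)<\log x$. In Theorem \ref{THard}, and for the Brownian ensemble, we have $\Lambda_n=E_n\Lambda$. So (a)--(c) follow from Stirling's formula for $\Lambda$. This is where $m\geq2$ is used.

For the Ginibre product in Theorem \ref{TSoft},
$$\log\Lambda_n(u)=-yu+\sum_{k=0}^m\big[\log\Gamma(u+\theta N_k)-\log\Gamma(\theta N_k)-u\psi(\theta N_k)\big].$$
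We have $\sum_k\psi'(\theta N_k)\to\gamma/\theta$, and the cubic Taylor remainder is $O(\sum_kN_k^{-2})=O(1/n)$ for fixed $u$. This gives (a). Since $\psi'$ is decreasing, $\log\Lambda_n(-r)\geq yr+\gamma r^2/(4\theta)$, which gives (c). For $x>0$ and real $\tau$,
$$-2\log\Big|\frac{\Gamma(x+i\tau)}{\Gamma(x)}\Big|=\sum_{l\geq0}\log\Big(1+\frac{\tau^2}{(x+l)^2}\Big)\geq\frac{|\tau|\min(|\tau|,x)}{2x} .$$
Summing over $x=\theta N_k+c$, we obtain
$$|\Lambda_n(c+i\tau)|\leq\Lambda_n(c)\exp\big(-|\tau|\min(|\tau|,n)/C_0\big),$$
and (b) follows.
\end{proof}

\emph{Convergence of the Pfaffians.} On $R$ the function $1/\Gamma(u+1-\theta)$ grows like a power of $|u|$ times $e^{\pi|\im u|/2}$. By (a) and (b) the entries of $B$ converge. They are also bounded by some $K_0$, uniformly in $j$, $l$, $n$, and in $\zeta$ from a compact set. The entries of $C$ converge by (a).

We claim that $|C_{jl}|\leq v_jv_l$ for a summable sequence $(v_j)$ independent of $n$. For $\beta=1$ this is immediate from (c). For $\beta=4$ the sequence $|\kappa_j|$ is log-convex. Bounding each $|\kappa_i|$ in the numerator of $C_{jl}$ by $|\kappa_{i-1}\kappa_{i+1}|^{1/2}$, we get $|C_{jl}|\leq|\kappa_j\kappa_{l-1}|^{-1/2}$, and (c) applies again. By Hadamard's inequality, for $|S|=2k$,
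$$|\Pf(C_S)\Pf(B_S)|\leq(2kK_0)^k\prod_{j\in S}v_j .$$
The sum of these bounds over all $S$ is at most $\sum_k(2kK_0)^k(\sum_jv_j)^{2k}/(2k)!$, which is finite. Hence $\Pf(C,B)\to\mathcal G_\beta(\zeta;\Lambda)$ locally uniformly in $\zeta\in\C$.

It follows, with the help of (\ref{UV}) when $\beta=1$, that the probability generating functions of the counting variables converge locally uniformly on $\C$. So these variables converge in distribution, and the limits have the stated generating functions.

\emph{Tightness.} Fix $y$. Let $\xi_1\geq\xi_2\geq\ldots$ be the eigenvalues of the matrix $\widetilde X$, equal to $X^{-1}/s$ or $X/s$ according to the case. We have shown that the distribution function of each $\xi_k$ converges. It remains to prove that $\log\xi_k$ is tight.

Write $\widetilde X=O\operatorname{diag}(\xi)O^*$, where $O$ is Haar distributed and independent of $\xi$. If $O_k$ is the upper left $k\times k$ block of $O$, then
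$$\Delta_k(\widetilde X)\geq\xi_1\ldots\xi_k\det(O_k^*O_k).$$
The determinant on the right is a product of independent Beta variables with parameters $(\theta i,\theta(n-k))$, $i=1,\ldots,k$, and it equals $1$ if $k=n$. Taking moments of order $c$ and using (\ref{symbol}), we get
\begin{align*}
\E(\xi_1\ldots\xi_k)^c&\leq\prod_{i=1}^k\frac{\Lambda_n(\rho_i+c)\,\Gamma(\theta i)}{\Lambda_n(\rho_i)\,\Gamma(\theta i+c)}\\
&\leq C_0^k\,(k!)^{-c}\Lambda_n(\rho_k)^{-c/\theta}\leq C_0^k\,(k!)^{-3c}.
\end{align*}
The second inequality uses log-convexity, in the form $\Lambda_n(\rho_i+c)/\Lambda_n(\rho_i)\leq(\Lambda_n(\rho_{i-1})/\Lambda_n(\rho_i))^{c/\theta}$ for $i\geq2$. The third uses the lower bound in (c). Thus $\Prob(\xi_k>Tk^{-3})\leq(C_0T^{-c})^k$ for all $k$ and $T$, and the sum $\Sigma=\sum_k\xi_k^{1/2}$ is tight.

Now fix $k$. By (\ref{symbol}) and (a), the moments $\E\big(n^k\Delta_k(\widetilde X)\big)^{-c}$ are bounded. Proposition \ref{PSph}(d) at $u=\rho$ gives $\E[\Delta_k(\widetilde X)\mid\xi]=\mathsf e_k(\xi)/\binom nk$. By Markov's inequality, $1/\mathsf e_k(\xi)$ is tight. Every monomial of $\mathsf e_k(\xi)$ contains some $\xi_i$ with $i\geq k$, so that
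$$\mathsf e_k(\xi)\leq\xi_k^{1/2}\,\Sigma^{2k-1}.$$
Hence $1/\xi_k$ is tight as well. Theorems \ref{THard} and \ref{TSoft} are proved.\qed

\end{document}
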